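# Bow shocks with a sonic line: existence beyond the sonic and detachment angles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct steady potential flows past convex bodies in which the gas is subsonic behind the central part of a bow shock and then accelerates smoothly to supersonic speed. For every adiabatic exponent, every supersonic Mach number, and every nose half-angle above the sonic angle and at most $90^\circ$, we obtain such a flow in the whole exterior of a suitable convex body. The shock is detached exactly when the nose angle exceeds the detachment angle. We also solve Frankl's 1945 problem of transonic flow past a prescribed finite wedge, for every supersonic Mach number and an explicit range of angles.

## 1. Introduction

Steady plane potential flow of a polytropic gas, $\gamma>1$, is governed by
$$\operatorname{div}(\rho U)=0,\qquad \operatorname{curl}U=0,\qquad c^2=\rho^{\gamma-1}=\tfrac{\gamma+1}2-\tfrac{\gamma-1}2q^2,\tag{1}$$
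where $q=|U|$. The Mach number is $M=q/c$, and the sonic speed is normalized to $q=1$. An *entropy solution* is a weak solution that is tangent to the body and whose density increases across shocks in the direction of flow.

Let a uniform stream $U_\infty=(q_\infty,0)$ with $M_\infty>1$ meet a symmetric wedge of half-angle $\theta_w$. There are two critical angles $\theta_s<\theta_d<\pi/2$. The state behind the straight weak shock is supersonic for $\theta_w<\theta_s$ and subsonic for $\theta_s<\theta_w\le\theta_d$. For $\theta_w>\theta_d$ there is no straight attached shock. The classical picture [CF] then has a detached bow shock, a bounded subsonic pocket, a sonic line, and supersonic flow downstream.

### Previous results

- Attached shocks with purely supersonic or purely subsonic downstream flow are stable under small perturbations; see for example [Z] and [CCF].
- At $\theta_w=\theta_s$, Lai [La] constructed a local sonic–supersonic flow behind a shock that meets an expansion fan. That paper is our starting point.
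- Bae and Xiang [BX] constructed detached shocks ahead of blunted wedges for large $M_\infty$, with the strong shock at infinity. An earlier result in a bounded domain, for $\theta_w<\theta_d$, is [CCJ].
- Elling [E] constructed, for all $\gamma$ and $M_\infty$, infinitely many blunt convex bodies whose bow shock is of weak type at infinity.
- Frankl [F] reduced the finite-wedge problem to a mixed-type problem in the hodograph plane and proved uniqueness results. Its transonic approximation was solved numerically in [VW].

In [BX] and [E] the flow behind the shock is subsonic everywhere. The case with a sonic line is singled out as a challenge in [E] and [Hu]. I know of no earlier existence theorem for it.

### New results

All flows are symmetric about the $x$-axis. We describe the half $y\ge0$.

**Theorem 1 (global transonic bow shocks).** *Let $\gamma>1$ and $M_\infty>1$. There is $l_0>0$ such that for every $\theta_w\in(\theta_s,\pi/2]$ and every $\theta_\infty\in(\theta_s-l_0,\theta_s)$ there are a convex body and an entropy solution in its whole exterior with the following properties.*

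(a) *The upper boundary of the body is a $C^1$ curve. It starts at the origin $O$ with a segment of inclination $\theta_w$ and ends with a ray of inclination $\theta_\infty$.*

(b) *There is exactly one shock, a convex $C^1$ graph $x=f(y)$, and $U=U_\infty$ ahead of it. If $\theta_w\le\theta_d$, the shock is attached at $O$ and $U(O)$ is the weak-shock state. If $\theta_w>\theta_d$, it is detached: $f(0)<0$.*

(c) *Behind the shock, a smooth sonic arc joins the body to the shock. It separates a bounded subsonic region from a supersonic region, and $U$ is $C^\infty$ across it.*

(d) *Behind the shock, $U$ is continuous up to the boundary, and it is $C^1$ in the interior except on two characteristic arcs. Outside a bounded set it equals the supersonic weak-shock state of deflection $\theta_\infty$.*

For $\theta_w=\pi/2$ the body is blunt. As in [E], part of the body is produced by the construction. Here that part is the rounded shoulder, which contains an arc where the speed is exactly sonic.

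In the second theorem the body is prescribed. Let $\nu(M)$ be the Prandtl–Meyer angle, and define $M_\gamma>1$ and $L_\gamma$ by
$$(3\gamma-1)M_\gamma^4+(12-8\gamma)M_\gamma^2=16,\qquad L_\gamma=2\nu(M_\gamma).$$

**Theorem 2 (Frankl's problem).** *Let $\gamma>1$, $M_\infty>1$, $\theta_w\le\pi/2$ and $0<\theta_w-\theta_s<L_\gamma$. Consider the finite wedge with face $OB$, where $B=(\cos\theta_w,\sin\theta_w)$.*

*There is an entropy solution $U\in C^1(D)\cap C(\overline D\setminus\{B\})$ in a domain $D$ bounded by $OB$, a shock, a characteristic from $B$ to the shock, and, if $\theta_w>\theta_d$, a segment of the axis. It has properties* (b) *and* (c). *There is a centered expansion fan at $B$. The sonic line joins $B$ to an interior point $P$ of the shock arc, and $D$ extends beyond the limiting characteristic $BP$. Up to that characteristic, the hodograph solution is unique in the class described in Section 6.*

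For air, $L_\gamma\approx21.1^\circ$, while $\theta_d-\theta_s\approx1.5^\circ,\ 9^\circ,\ 16^\circ$ at $M_\infty=1.5,\ 3,\ 5$. So Theorem 2 follows the shock from the sonic angle through detachment. It does not describe the flow far behind the shoulder.

### Method

The hodograph equations are linear. The difficulty is to find a solution whose map to the physical plane is invertible.

We replace the supersonic region by a nonlocal condition on the sonic line with a decreasing kernel. This combines Tricomi's classical reduction with the sign condition of Agmon, Nirenberg and Protter [ANP]. The main step then shows that the gradient of the stream function omits a quadrant, which excludes both branch points and limit lines. For Theorem 1 we add a thin-obstacle term on the sonic line. It creates a sonic wall arc, as in the bodies of Gilbarg and Shiffman [GS], and makes the reflected compression waves reach the wall before they focus.

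## 2. The hodograph problem

Write $U=qe$, where $e=(\cos\theta,\sin\theta)$ and $e^\perp=(-\sin\theta,\cos\theta)$. Set
$$t=\theta_w-\theta,\qquad \sigma=\int_q^1\rho\,\frac{dq}q,\qquad K(\sigma)=\frac{1-M^2}{\rho^2}.$$
Subsonic states have $\sigma>0$, and $K'(0)>0$. Chaplygin's equations for the potential $\varphi$ and stream function $\psi$ are
$$\varphi_t=\psi_\sigma,\qquad \varphi_\sigma=-K\psi_t,\qquad\text{so that}\qquad K\psi_{tt}+\psi_{\sigma\sigma}=0.\tag{2}$$
We write $G=(w,h)=(\psi_t,\psi_\sigma)$. By (2), the form
$$dX=\frac eq\,d\varphi+\frac{e^\perp}{\rho q}\,d\psi\tag{3}$$
is closed. The map $X=(x,y)$ has Jacobian $(h^2+Kw^2)/(\rho q^2)$. If $X$ is a diffeomorphism, then $U=(qe)\circ X^{-1}$ solves (1).

**The shock polar.** Put $j=\rho q$. The relation $(\rho U-\rho_\infty U_\infty)\cdot(U-U_\infty)=0$ gives $\theta=\Theta$, where
$$1-\cos\Theta=\frac{(q_\infty-q)(j-j_\infty)}{q_\infty(j+\rho_\infty q)},\qquad q_N\le q\le q_\infty .$$
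Here $q_N<1$ is the speed behind the normal shock. The $q$-derivative of the right side has the sign of
$$\rho_\infty j_q\,(q_\infty^2-q^2)-(j^2-j_\infty^2).$$
This expression is strictly decreasing on $[q_N,1]$ and negative on $[1,q_\infty)$. Hence $\Theta$ has a single critical point, its maximum $\theta_d$, and that point is subsonic. We regard $\Theta$ as a function of $\sigma$. Then $\Theta(0)=\theta_s$ and $\Theta'(0)=q_\infty\sin\theta_s/(q_\infty^2-1)$.

The Rankine–Hugoniot conditions hold if $dX\perp U-U_\infty$ along the polar. By (3), this means
$$d\varphi=\Lambda\,d\psi,\qquad \Lambda=\frac{(\rho+\rho_\infty)qq_\infty\sin\Theta}{\rho\rho_\infty(q_\infty^2-q^2)}\ge0.\tag{4}$$
Where $K>0$, this is an oblique derivative condition. Near $\sigma=0$ it reads
$$h=\kappa w,\qquad \kappa=\frac{\Lambda\Theta'-K}{\Lambda+\Theta'}\in(0,\Theta').\tag{5}$$
We record that
$$\frac{\Theta'(0)}{\Lambda(0)}=\frac{\rho_\infty}{1+\rho_\infty}<\frac12 .\tag{6}$$

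**The subsonic domain.** Let $L=\theta_w-\theta_s$, $S=(L,0)$, $I=(0,L)\times\{0\}$ and $T(\sigma)=\theta_w-\Theta(\sigma)$.

- If $\theta_w\le\theta_d$ (the *attached case*), let $\sigma_V$ be the first positive zero of $T$, and let $V=(0,\sigma_V)$. This is the weak-shock state.
- If $\theta_w>\theta_d$ (the *detached case*), put $\Theta=0$ for $q<q_N$ and $\sigma_V=\infty$. Let $V$ be the stagnation point $\sigma=\infty$.

Set $\Omega=\{0<\sigma<\sigma_V,\ 0<t<T(\sigma)\}$. Its boundary consists of $I$, an arc of the polar, and the *walls*. The walls are $t=0$ and, in the detached case, the axis $t=\theta_w$.

## 3. The supersonic side

For $\sigma\le0$ put $k=\sqrt{-K}$. The Prandtl–Meyer angle is $\nu=\int_\sigma^0k\,d\sigma$. Regard $k$ and $s=\sqrt k$ as functions of $\nu$. Differentiation gives
$$\frac{k'}k=\frac{(\gamma+1)M^4}{2(M^2-1)^{3/2}},\qquad 
\frac{s''}s=\frac{(\gamma+1)M^4\,[(3\gamma-1)M^4+(12-8\gamma)M^2-16]}{16(M^2-1)^3}.$$
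Thus $s'>0$, and $a:=-s''>0$ for $0<\nu<L_\gamma/2$. Near zero, $k\asymp\nu^{1/3}$ and $a=O(\nu^{-11/6})$. In the coordinates $\xi=t-\nu$, $\zeta=t+\nu$, the equation $KF_{tt}+F_{\sigma\sigma}=0$ becomes
$$4(sF)_{\xi\zeta}=aF.\tag{7}$$

Let $\Sigma=\{\nu=n(t):0<t\le t_1\}$, where $n\in C^1$, $n(0)=0$, $0\le n'<1$, and $Z:=t_1+n(t_1)<L_\gamma$. Let $H$ be the closed triangle bounded by $\Sigma$, $\xi=0$ and $\zeta=Z$, with the side $\xi=0$ removed.

For $p=(\xi,\zeta)\in H$, let $p_*=(\xi,\zeta_*)$ be the point of $\Sigma$ with the same $\xi$. Define $\mathcal TF=F$ on $\Sigma$, and elsewhere
$$\mathcal TF(p)=\frac1{s(p)}\Big[s(p_*)F(p_*)+\frac14\int_0^\xi\!\!\int_{\zeta_*}^\zeta aF\,d\zeta'd\xi'\Big].$$
The part of the rectangle with $\nu<r$ contributes $O(r^{1/6})\|F\|_\infty$. So for bounded $F$ the integral converges and is continuous in $p$.

**Lemma 3.** *Let $g\in C[0,t_1]$ with $g(0)=0$. There is a unique $F=Eg\in C(\overline H)$ with $F=\mathcal TF$, $F=g$ on $\Sigma$, and $F=0$ on $\xi=0$. The operator $E$ is linear and positive, with norm at most one. It is causal: if $g$ vanishes up to a point $b\in\Sigma$, then $Eg=0$ for $\xi\le\xi(b)$.*

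*If $g\ge0$ is only bounded and continuous on $(0,t_1]$, then $Eg:=\lim_i E(\min(it,1)g)$ is continuous on $H$, equals $g$ on $\Sigma$, and is fixed by $\mathcal T$.*

*Proof.* Every affine function $F$ of $(t,\sigma)$ solves (7). Integrating over the rectangle gives
$$s(p)\,(F-\mathcal TF)(p)=(sF)(0,\zeta)-(sF)(0,\zeta_*).\tag{8}$$
In particular $\mathcal T1<1$ off $\Sigma$. So a continuous fixed point cannot attain a positive maximum over any set $\{\xi\le\xi(b)\}$ at a point off $\Sigma$. This gives uniqueness, positivity, the norm bound and causality.

For existence, let $b\in\Sigma$ have $t$-coordinate $t_b$. Suppose $\eta,\lambda\ge0$ satisfy $|g(t)-g(t_b)|\le\eta+\lambda(t_b-t)$ on $[0,t_b]$. Put
$$F^\pm=g(t_b)\pm\big[\eta+\lambda\big(t_b-t+k(Z/2)|\sigma|\big)\big].$$
The functions $\pm F^\pm$ are nondecreasing in $\zeta$ and nonnegative on $\xi=0$. By (8), $\mathcal TF^+\le F^+$ and $\mathcal TF^-\ge F^-$.

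Consider the Borel functions $F$ with $F=g$ on $\Sigma$, $|F|\le\|g\|_\infty$, and $F^-\le F\le F^+$ on $\{\xi\le\xi(b)\}$ for all such $b,\eta,\lambda$. This class is convex, is invariant under $\mathcal T$, and contains $p\mapsto g(p_*)$. The operator $\mathcal T$ turns weak-* convergence in this class into pointwise convergence. Hence a subsequence of the Cesàro means of iterates converges to a fixed point $F$ in the class.

Continuity of $F$ where $\nu>0$ follows from $F=\mathcal TF$. Continuity where $\nu=0$ follows from the barriers with $b=p_*$.

In the last assertion the sequence is increasing and bounded. The same two continuity arguments apply to its limit, because the barriers are uniform in $i$ when $t_b$ stays away from zero. ∎

Given $g\ge0$ as in the lemma and a constant $\delta\ge0$, define on $H$, in $(t,\nu)$ coordinates,
$$w=Eg,\qquad h=\delta+kw+\int_\nu^{\zeta/2}k'(r)\,w(\zeta-r,r)\,dr.\tag{9}$$
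Put $w=0$ and $h=\delta$ for $\xi\le0$. Both functions are bounded, and continuous on $H$.

The identity $w=\mathcal Tw$ shows that $w$ solves (7) in distributions, also across $\xi=0$. Equivalently, $(kw_\xi)_\zeta+(kw_\zeta)_\xi=0$. By (9), $h_\xi=kw_\xi$. Hence $h_\zeta+kw_\zeta$ is independent of $\xi$, and so it vanishes.

These two equations say that $d\psi=w\,dt+h\,d\sigma$ and $d\varphi=h\,dt-Kw\,d\sigma$ are closed. We obtain a solution of (2) that is Lipschitz in $(t,\sigma)$ and $C^1$ on $H$. We normalize it by $\psi=\delta\sigma$ for $\xi\le0$, and call it the solution *generated by* $(g,\delta)$. It satisfies
$$\varphi_\xi=k\psi_\xi=\tfrac12(h+kw),\qquad \varphi_\zeta=-k\psi_\zeta=\tfrac12(h-kw).\tag{10}$$

If $\delta>0$, or if $g$ vanishes identically on no interval $(0,r)$, then
$$h>kw\ge0\quad\text{on }H.\tag{11}$$
For $\delta>0$ this is clear. In the other case, $sw$ is nondecreasing in $\zeta$, so $w>0$ on strips of lines $\xi=\text{const}$ arbitrarily close to $\xi=0$. The integral in (9) is therefore positive.

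**Lemma 4.** *Let $n\equiv0$. There is a nonincreasing function $\Pi\ge0$ on $(0,Z)$, with $\int_0^r\Pi\le k(r/2)$, such that*
$$h(t,0)=\delta+(\Pi*g)(t),\qquad (\Pi*g)(t)=\int_0^t\Pi(r)g(t-r)\,dr .$$

*Proof.* We may take $\delta=0$. By dominated convergence, we may take $g$ continuous with $g(0)=0$. The map $g\mapsto h(\cdot,0)$ is positive and causal. By uniqueness it commutes with delays in $t$. So it is convolution with a positive measure $\Pi$. Causality and (9) give $\Pi([0,r))\le k(r/2)$, so there is no atom at zero.

Suppose $g\ge0$ is supported in $(0,r)$. For $t>r$ we have $w(t,0)=0$. Since $w_\sigma=h_t$,
$$\partial_t\Big(\frac1\sigma\int_0^\sigma h\,d\sigma'\Big)=\frac{w}\sigma\le0\qquad(\sigma<0).$$
Letting $\sigma\uparrow0$ shows that $\Pi*g$ is nonincreasing on $(r,Z)$. Now let $g$ approximate the Dirac mass at zero. ∎

## 4. The subsonic side

Write $\tau(t)=\psi(t,0)$.

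**Proposition 5.** *Let $\theta_w\in(\theta_s,\pi/2]$ and $\delta\ge0$. Let $\Pi\ge0$ be nonincreasing and integrable on $(0,L)$. There is a solution of (2) in $\Omega$, smooth up to the boundary away from $\overline I\cup\{V\}$ and Lipschitz near $\overline I$, with the following properties.*

1. *$0<\psi\le1$ in $\Omega$, $\psi=0$ on the walls, and $\psi(S)=1$. Along the polar, (4) holds and $\psi$ strictly decreases away from $S$.*
2. *$G\ne0$ in $\Omega$.*
3. *$\tau$ is nondecreasing. If $t_0$ is its last zero, then $\varphi(\cdot,0)$ is strictly increasing on $[0,t_0]$, and $\varphi_t(\cdot,0)=\delta+\Pi*\tau'$ on $(t_0,L)$.*
4. *If $\delta=0$, then $t_0=0$. As $\delta\to\infty$, $t_0\to L$.*
5. *$G$ and $\tau'$ have limits at $S$, with $w(S)=\tau'(L)$ and $\kappa(0)w(S)=h(S)=\delta+(\Pi*\tau')(L)$.*
6. *At $V$, $\psi$ tends to zero and $X$ has a finite limit.*

Besides maximum principles and local elliptic estimates, we use two classical facts.

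- **Mixed problems [Li1, Li2].** Take a bounded piecewise smooth plane domain without cusps and a uniformly elliptic equation of the form (2). Prescribe uniformly oblique conditions, with the maximum-principle sign, on smooth arcs with disjoint closures. Prescribe continuous Dirichlet data on the rest of the boundary. Then there is a unique solution continuous on the closure. Oblique data in $C^{1/2}$ give local $C^{1,1/2}$ estimates.
- **Open mapping [AIM].** Where $K>0$, a nonconstant solution $G$ of $w_\sigma=h_t$, $h_\sigma=-Kw_t$ is an open map. Indeed $(w,-h)$ is locally quasiregular.

### Step 1. A regularized linear problem

In Steps 1–5, $K$ means $K+\varepsilon$, also in (5).

In the attached case we also alter the polar within distance $\varepsilon$ of $V$. We keep $\sigma$ nondecreasing and $t$ nonincreasing along it, and make it end on $t=0$ with a segment $\sigma=\text{const}$. On the altered part we take $\Lambda$ smooth, nonnegative, uniformly bounded, and zero near $t=0$.

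Now every corner except $S$ is removed by odd reflection across a wall. At the normal-shock point this uses the symmetry of the polar and the oddness of $\Lambda$ in $\theta$.

Put $z=L-t$. Fix small $\sigma_1,\kappa_0>0$ such that, for small $\varepsilon$,
$$\kappa\ge\kappa_0,\qquad \Theta'-K/\kappa\ge\kappa_0\qquad\text{on }[0,\sigma_1].$$
In $\Omega_1=\Omega\cap\{\sigma<\sigma_1\}$ we then have $\sigma\le z/\kappa_0$.

Let $c_0>0$ and $f\in C^{1/2}[0,L]$, with $f(0)=0$ and $0\le f\le c_0$. We claim that there is a unique solution with $\psi=0$ on the walls and at infinity, (4) on the polar, and
$$\psi_\sigma=c_0\psi-f\ \text{ on }I,\qquad\psi(S)=1.$$
It satisfies $0\le\psi\le1$ and $\|\psi\|_{C^{1,1/2}}\le C(\varepsilon,c_0)(1+\|f\|_{C^{1/2}})$.

To construct it, cut off the tip at $z=r$. On the cut prescribe the values of
$$\ell=1+(c_0-f(L))\big(\sigma-z/\kappa(0)\big),$$
which lie in $[0,1]$ for small $r$. In the detached case also cut at $\sigma=1/r$, with zero data. The resulting solutions lie in $[0,1]$.

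The function $\ell$ satisfies the conditions on $I$ and on the polar up to errors $O((1+\|f\|_{C^{1/2}})z^{1/2})$. For small fixed $\alpha>0$ put
$$b=(z^2-\alpha z\sigma-\alpha\sigma^2)^{3/4}.$$
Near $S$ we have $K<\alpha$, so $b$ is a supersolution. Also $-b_\sigma\gtrsim z^{1/2}$ on $I$, and $b_\sigma-\kappa b_t\gtrsim z^{1/2}$ on the polar. Comparison gives
$$|\psi-\ell|\le C(1+\|f\|_{C^{1/2}})z^{3/2},$$
uniformly in $r$. Let $r\to0$. Rescaled local estimates then give the $C^{1,1/2}$ bound up to $S$.

In the detached case let $\rho_0$ be the stagnation density. As $\sigma\to\infty$, $K\to\rho_0^{-2}+\varepsilon$ and $q\asymp \exp(-\sigma/\rho_0)$. The function $\exp(-\frac{5\sigma}{4\rho_0})\cos\frac32(t-\frac{\theta_w}2)$ is a supersolution for large $\sigma$. Hence
$$|\psi|+|G|\le Cq^{5/4}\quad\text{for large }\sigma,\tag{12}$$
uniformly in $\varepsilon$. Uniqueness and continuous dependence on $f$ in the supremum norm follow from the maximum principle.

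### Step 2. A truncated nonlocal condition

Choose smooth nonincreasing functions $\Pi_\varepsilon\ge\varepsilon$ on $[0,L]$ that converge to $\Pi$ in $L^1$. Put
$$D\tau=\Pi_\varepsilon(0)\tau+\Pi_\varepsilon'*\tau,\qquad
\mathcal N\tau=\max(D\tau,\varepsilon\tau)+\delta\min(\tau/\varepsilon,1).$$
If $\tau\in C^1$ and $\tau(0)=0$, then $D\tau=\Pi_\varepsilon*\tau'$, and
$$(D\tau)'(t)=\Pi_\varepsilon(t)\tau'(t)+\int_0^t\big(\tau'(t)-\tau'(t-r)\big)\,|\Pi_\varepsilon'(r)|\,dr.\tag{13}$$

Take $c_0=\Pi_\varepsilon(0)+\delta/\varepsilon$. If $\tau\in C^{1/2}$, $\tau(0)=0$ and $0\le\tau\le1$, then $f=c_0\tau-\mathcal N\tau$ is admissible in Step 1. By interpolation, the new trace has $C^{1/2}$ norm at most $C_\varepsilon(1+\|\tau\|_{C^{1/2}})^{1/2}$. Schauder's fixed point theorem therefore gives a solution with
$$h=\mathcal N\tau\quad\text{on }I .$$

At a zero of $\tau$ in $(0,L)$ we would have $h=0$, contrary to Hopf's lemma. So $\tau>0$ and $h>0$ on $(0,L]$.

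The Neumann datum is Lipschitz, so $\psi$ is locally $H^2$ up to $\overline I\setminus\{S\}$. We will use the following consequence, in which $w_\sigma$ on $I$ means $h_t$.

> **(R)** Let $F=\pm w+(\text{an affine function})$. If $F_\sigma\ge0$ a.e. on $I$ near a point, then $F$ has no local maximum at that point unless $F$ is constant.

Indeed, the even extension of $F$ in $\sigma$ is an $H^1$ subsolution, and $F$ is analytic in $\Omega$. For $F=w$, reflection in $t$ shows that (R) also holds at $(0,0)$.

### Step 3. The gradient omits a quadrant

We first show that $\psi$ is monotone along the polar. There is no local maximum in $\Omega$, on the open polar arc, or on $I$, where $h>0$. So for $0<\lambda<1$, every component of $\{\psi>\lambda\}$ in $\overline\Omega$ contains $S$.

Suppose $p_1$ lies on the polar between $S$ and $p_2$, with $\psi(p_1)<\lambda<\psi(p_2)$. Join $p_2$ to $S$ by a simple arc through $\Omega\cap\{\psi>\lambda\}$. On the region between this arc and the polar, $\psi$ attains its minimum in the interior or on the open polar arc. Both are impossible. Hence $\psi$ is nonincreasing away from $S$.

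Parametrize the polar away from $S$, so that $\dot\sigma\ge0$. Condition (4) says
$$G=\mu\,(\Lambda\dot\sigma-\dot t,\ -\Lambda\dot t-K\dot\sigma),\qquad \dot\psi=-\mu(\dot t^2+K\dot\sigma^2)\tag{14}$$
for some function $\mu$. Thus $\mu\ge0$. If $w<0$, then $\dot t>0$, and hence $h\le0$. On the walls $h=0$, and at infinity $G\to0$. So on these parts of the boundary, $G$ avoids the open quadrant
$$\mathcal Q=\{w<0<h\}.$$

Suppose $m=\min\tau'<0$. Since $\tau'(0)\ge0$ and $\tau'(L)=h(S)/\kappa(0)>0$, the minimum is attained at some $t'\in(0,L)$. No boundary value of $G$ lies in $\mathcal Q_m=\{w<m,\ h>0\}$. The set $G(\Omega)\cap\mathcal Q_m$ is therefore open and relatively closed in $\mathcal Q_m$. It is bounded, so it is empty.

Since $h>0$ near $(t',0)$, it follows that $w$ has a local minimum there. By (13), $(D\tau)'(t')<0$. Both $\tau$ and $D\tau$ thus decrease near $t'$, and so does $h=\mathcal N\tau$. By (R), $w\equiv m$. This is impossible, because $w\ge0$ on $t=0$.

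Hence $\tau'\ge0$. The same open-and-closed argument now gives
$$G(\Omega)\cap\mathcal Q=\emptyset.\tag{15}$$
Moreover $D\tau\ge\varepsilon\tau$, so the truncation is inactive:
$$h=\Pi_\varepsilon*\tau'+\delta\min(\tau/\varepsilon,1)\quad\text{on }I.\tag{16}$$

### Step 4. A gradient bound independent of $\varepsilon$

On $\sigma=\sigma_1$, local estimates give $|G|\le C$. In $\Omega_1$, the function $h$ solves
$$h_{tt}+(h_\sigma/K)_\sigma=0.$$
So do $z$ and $Y(\sigma)=\int_0^\sigma K$. Differentiating (5) along the polar gives
$$\mathcal Bh=-\frac{K\kappa'}{\kappa^2}h,\qquad 
\mathcal B=\Big(\Theta'-\frac K\kappa\Big)\partial_\sigma+K\Big(1+\frac{\Theta'}\kappa\Big)\partial_t .$$
The field $\mathcal B$ points outward, since its product with the normal $(1,\Theta')$ is $K+\Theta'^2$. Also $\mathcal BY\ge\kappa_0K$.

Let $\|\cdot\|$ be the supremum norm on $\Omega_1$. For a constant $C_0$ independent of small $\sigma_1$ and $\varepsilon$, the functions $\pm h-C_0\|h\|Y$ have no maximum on the open polar arc. Choose $\sigma_1$ so that $C_0Y(\sigma_1)\le\frac12$. Then
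$$\|h\|\le C+2\sup_I h .$$

If $w$ has a positive maximum on $\overline I\setminus\{S\}$, then (13) and (16) show that $h$ increases near that point. By (R), $w$ is then constant. Points of the open wall are interior points after reflection. Hence the maximum of $w$ is attained on the closed polar arc or on $\sigma=\sigma_1$. Also $w\ge0$ on $\partial\Omega_1\setminus\{\sigma=\sigma_1\}$. Therefore
$$\|w\|\le C+\|h\|/\kappa_0 .$$

Finally, $\tau'\ge0$ and $\int\tau'=1$. So for each $r\in(0,L)$,
$$\sup_I h\le\delta+\|w\|\int_0^r\Pi_\varepsilon+\Pi_\varepsilon(r).$$
The kernels are uniformly integrable, and $\Pi_\varepsilon(r)\le C/r$. Choosing $r$ small gives $\|G\|\le C$.

### Step 5. Equicontinuity at $S$

By Step 4, $\tau>\varepsilon$ on a fixed interval near $L$. By (16), the functions $h|_I$ are equicontinuous there.

Fix $\eta>0$, and choose $C_1$ with $\mathcal B(z+C_1Y)\ge K$. For large $\lambda$, the maximum principle gives $|h-h(S)|\le\eta+\lambda(z+C_1Y)$ in $\Omega_1$. So $h$ is equicontinuous at $S$. The same holds along the polar for $w=h/\kappa$.

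Now put
$$F=\pm(w-w(S))-\eta-\lambda(2z/\kappa_0-\sigma).$$
For large $\lambda$, $F\le0$ on $\partial\Omega_1\setminus I$. Suppose $F$ has a positive maximum at $(t',0)$. Then $L-t'=O(1/\lambda)$, and
$$\pm\big(\tau'(t'-r)-\tau'(t')\big)\le C\min(\lambda r,1).$$
By (13) and an integration by parts,
$$\pm h_t(t',0)\ge-C-C\lambda\int_0^{1/\lambda}\Pi_\varepsilon=-o(\lambda),$$
uniformly in $\varepsilon$. For large $\lambda$ this gives $F_\sigma=\pm h_t+\lambda>0$ near $t'$, contrary to (R). Thus $F\le0$, and $G$ is equicontinuous at $S$.

### Step 6. The limit

Let $\varepsilon\to0$ along a subsequence. The solutions converge smoothly away from $\overline I\cup\{V\}$ and uniformly on $\overline{\Omega}_1$. This gives the boundary conditions, the monotonicity of $\tau$, the identity on $(t_0,L)$, and assertion 5. The strong maximum principle gives $\psi>0$.

If $\psi$ were constant on an arc of the polar, its gradient would vanish there. Then $\psi$ would be constant by Holmgren's theorem. This proves assertion 1.

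The limit $G$ satisfies (15). It is not constant, since $h=0$ on the wall, $h=\kappa w$ near $S$, and $\psi\not\equiv0$. So $G(\Omega)$ is open, and it cannot contain $0\in\overline{\mathcal Q}$. This proves assertion 2.

For large $\lambda$, the function
$$\exp\big(\lambda(\sigma-(t-t')^2)\big)-1\tag{17}$$
is a subsolution on $\{(t-t')^2<\sigma<r\}$. Hence $\psi/\sigma$ has a positive lower bound near each compact subset of $I$. On $(0,t_0)$ we have $\psi/\sigma\to\varphi_t(\cdot,0)$ in distributions as $\sigma\downarrow0$. So $\varphi(\cdot,0)$ is strictly increasing there, which completes assertion 3.

If $\delta=0$, (16) gives $\varphi_t(\cdot,0)=0$ on $(0,t_0)$, and therefore $t_0=0$. Next suppose $t_0\le L-r$. Then $h\ge\delta$ on $(L-r,L)$ in the weak sense. Test (2) with a fixed cutoff $\chi\ge0$ supported near the middle of this interval, with $\chi_\sigma=0$ on $I$. We get
$$\delta\int_I\chi\le\iint|K\chi_{tt}+\chi_{\sigma\sigma}|.$$
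So $\delta\le C(r)$. This proves assertion 4.

In the detached case, assertion 6 follows from (12) and (3).

In the attached case, (14) gives $w\ge0$ on the whole approximate boundary, so $w\ge0$ in $\Omega$. Green's formula, (4) and the monotonicity on the polar give
$$\iint_{\Omega\setminus\Omega_1}(Kw^2+h^2)\le C+C\int_{\rm polar}\psi\,|d\psi|\le C,$$
first for the approximations and then for the limit. The function $1/T(\sigma)$ is not integrable at $\sigma_V$. So, by Cauchy–Schwarz, there are $\sigma_i\uparrow\sigma_V$ with $\int_0^{T(\sigma_i)}|G|\,dt\to0$.

Monotonicity along the polar and $w\ge0$ now give $\psi\to0$ at $V$. By (4), $\varphi$ converges along the polar. Since $\varphi_\sigma\le0$, for $\sigma>\sigma_i$ the value $\varphi(t,\sigma)$ lies between $\varphi(t,\sigma_i)$ and a polar value near $V$. So $\varphi$ has a limit at $V$. Finally, $X-\varphi e/q-\psi e^\perp/(\rho q)$ has bounded gradient near $V$. Hence $X$ has a limit too. ∎

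## 5. Crossing the sonic line

Take $\Pi$ from Lemma 4 on an interval $(0,Z_0)$ with $Z_0<L_\gamma$, and extend it by zero. Apply Proposition 5, and **assume that $L-t_0<Z_0$**. We use Section 3 with the origin of $t$ moved to $t_0$. Thus $\xi=t-t_0-\nu$ and $\zeta=t-t_0+\nu$.

**Smoothness.** Approximate $\tau'$ in $L^1(t_0,L)$ by uniformly bounded continuous functions $g_i\ge0$ with $g_i(t_0)=0$. The solutions generated by $(g_i,\delta)$ are uniformly Lipschitz. By Lemma 4, a subsequential limit has the same traces $\psi$ and $\varphi$ on $(t_0,L)$ as the subsonic solution, after adding a constant to $\varphi$. Their union is a distributional solution of (2) across this segment.

We apply Hörmander's theorem [H, Theorem 26.1.1]. For an operator with real principal symbol, the wave front set of a solution lies in the characteristic set and is invariant under the Hamilton flow.

Since $K'(0)\ne0$, a null bicharacteristic over $(t',0)$ projects onto both branches of the cusp $t\pm\nu=t'$. The branch $t+\nu=t'$ enters the region $\xi<0$, where $\psi=\delta\sigma$ is smooth. Therefore $\psi$ is $C^\infty$ near $(t_0,L)\times\{0\}$.

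In particular, $\tau'$ is bounded and continuous on $(t_0,L]$. From now on we use the solution generated by $(\tau',\delta)$ itself. The same argument shows that it joins the subsonic solution smoothly.

**Continuation along the shock.** Extend the polar past $S$ to a point $S'$ with $t=L+l$. Take $l$ so small that $\Theta'>k$ and $\Lambda>k$ on the added arc, and $Z:=\zeta(S')<Z_0$. The sonic segment $(t_0,L]$ and this arc form a curve $\Sigma$ as in Section 3, with $n'=k/\Theta'$ on the arc. There,
$$\kappa-k=\frac{(\Lambda-k)(\Theta'-k)}{\Lambda+\Theta'}>0,\qquad 
\Theta'-\kappa=\frac{\Theta'^2-k^2}{\Lambda+\Theta'}>0.\tag{18}$$

Put $g=\tau'$ on $(t_0,L]$. By (9), the shock condition (5) on the added arc is
$$(\kappa-k)g(t)=\delta+J(t),\qquad J(t)=\int_{n(t)}^{\zeta/2}k'\,Eg\;d\nu.\tag{19}$$
The integral runs along the line $\zeta=\text{const}$ through $(t,n(t))$. By Proposition 5(5), equation (19) holds at $t=L$.

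Suppose it is solved up to $t'$. By causality, changing $g$ on $[t',t'+r]$ affects the integrand only on a $\nu$-interval of length at most $r/2$. Since $k$ is uniformly continuous, (19) defines a contraction on the nonnegative continuous extensions of $g$, for a fixed small $r$. Finitely many steps solve (19) up to $L+l$.

Inequality (11) holds, because $t_0$ is the last zero of $\tau$. So $X$ has positive Jacobian on $H$. By Proposition 5(2), it also has positive Jacobian on $\Omega$. Along the added arc, (18) and (19) give
$$\frac{d\psi}{dt}=\Big(1-\frac\kappa{\Theta'}\Big)g=\frac{\Theta'+k}{\Theta'(\Lambda-k)}\,(\delta+J)>0.\tag{20}$$

## 6. The physical flow and the proof of Theorem 2

**Lemma 6.** *Let $X$ be continuous on a closed Jordan domain, and $C^1$ with positive Jacobian in its interior. Suppose the image of the positively oriented boundary runs up a graph $x=f_+(y)$, $y_0\le y\le y_1$, then down a graph $x=f_-(y)$, and then possibly along a horizontal segment. Then $f_-<f_+$ on $(y_0,y_1)$, and $X$ is a diffeomorphism of the interior onto the region between the graphs.*

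*Proof.* A point off the boundary curve has as many preimages as its winding number. That number is $1$ where $f_-<x<f_+$, is $-1$ where $f_+<x<f_-$, and is $0$ elsewhere. Hence $f_-\le f_+$.

Since $X$ is open on the interior, it maps the interior into $\{f_-<x<f_+\}$, and it covers this set exactly once. By connectedness, every height in $(y_0,y_1)$ is attained in the interior. This gives strict inequality. ∎

Apply the lemma to
$$\mathcal D=\overline\Omega\cup\{V\}\cup\big(\overline H\cap\{\psi\ge0\}\big),$$
with $X(V)=O$. We follow its boundary, using (3) and (10).

1. On the wall $t=0$, Hopf's lemma gives $w>0$. So $\varphi$ increases from $V$ to $(0,0)$, and the image is a segment of inclination $\theta_w$.

2. On $[0,t_0]\times\{0\}$, $\psi=0$ and $\varphi$ strictly increases. The image is a $C^1$ arc of decreasing inclination $\theta$.

3. Next comes the set $\psi=0$ in $\overline H$. If $\delta=0$, it is the side $\xi=0$, on which $X$ is constant. If $\delta>0$, then $\psi<0$ on that side for $\nu>0$, while $\psi>0$ on $\Sigma$. Since $\psi_\xi>0>\psi_\zeta$, the zero set is an arc from $(t_0,0)$ to $\zeta=Z$ along which $\xi$ and $\zeta$ increase. So $t$ and $\varphi$ increase along it, and its image continues the wall with decreasing inclination.

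4. On $\Gamma=\{\zeta=Z,\ \psi\ge0\}$ we have $dX=(\rho ke+e^\perp)\,d\psi/(\rho q)$. The image is a characteristic, and $y$ strictly increases toward $S'$.

5. On the polar, conservation of mass gives $d\psi=\rho_\infty q_\infty\,dy$. By (20) and Proposition 5(1), $y$ strictly decreases from $X(S')$ to zero.

6. In the detached case, $w<0$ on the axis. So $\varphi$ increases toward $V$, and the image is a horizontal segment of positive length running from the shock to $O$.

Lemma 6 shows that $X$ is a diffeomorphism of the interior of $\mathcal D$ onto a domain $D$. It is also injective on the boundary, except on the collapsed side when $\delta=0$. Thus $U$ is $C^1$ in $D$, and continuous on $\overline D$ apart from the image of that side. It satisfies (1), the slip condition and the Rankine–Hugoniot conditions. In the detached case it extends smoothly across the open axis segment by reflection. The entropy condition holds because $q<q_\infty$ on the shock.

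Let $\omega$ be the inclination of the shock. The jump conditions give
$$q_\infty^2\sin^2\omega=\frac{q_\infty^2-q^2}{1-\rho_\infty^2\rho^{-2}}.$$
Up to a positive factor, this is a difference quotient of the strictly concave function $\rho^{-2}\mapsto q^2$. So $\omega$ is continuous and decreases as $q$ increases. The shock is therefore $C^1$ and convex. The sonic arc is $X((t_0,L)\times\{0\})$. This proves (b) and (c) in $D$.

**Existence in Theorem 2.** Choose $\delta=0$ and $L<Z_0<L_\gamma$. Then $t_0=0$, and Section 5 applies. Rescale $X$ so that the face has length one. The side $\xi=0$ is the Prandtl–Meyer curve $\theta+\nu=\theta_w$, and it collapses to $B$. The characteristics $\zeta=\text{const}$ form the centered fan. The limiting characteristic is $\zeta=L<Z$, and it ends at $P=X(S)$.

**Uniqueness.** Frankl's problem asks for a solution of (2) on $\mathcal D$, with $H$ cut off at $\zeta=L$. The conditions are (4) on the polar and $\psi=0$ on the walls and on $\xi=0$. We take $\psi$ continuous, and $C^1$ except at $V$ and on $\xi=0$. In this class the solution is unique up to a constant factor, which the length of $OB$ fixes. The argument is that of [ANP].

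Suppose $\psi(S)=0$ and $\max\psi>0$. Integrating (7) gives $\psi=E\tau$ in $H$, so the maximum is attained on $\overline\Omega$. By the strong maximum principle and Hopf's lemma, it is attained on $I$. There the barrier (17) gives $\psi_\sigma<0$. This is impossible at an interior maximum of a $C^1$ function. The same argument applies to $-\psi$, so $\psi=0$. ∎

**Remark (the sonic limit).** Let $L=\theta_w-\theta_s\downarrow0$ in Theorem 2. Then $\Omega$ has diameter $O(L)$, so throughout the subsonic region $U$ is within $O(L)$ of the state behind the sonic shock.

By Lemma 4, $\varphi$ varies along the sonic line by at most $k(L/2)\psi(S)$. It varies by $1+O(L)$ along $OB$, and by $(\Lambda(0)+O(L))\psi(S)$ along the shock arc $OP$. Hence $\psi(S)$ stays bounded, and the sonic line lies within $O(L^{1/3})$ of the normal to the face at $B$. The subsonic region thus converges to a triangle of uniform sonic flow, the configuration from which [La] starts.

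## 7. Proof of Theorem 1

Fix $Z_0=L_\gamma/2$, and put $l=\theta_s-\theta_\infty$. By Proposition 5(4), $L-t_0<l$ for all large $\delta$. Then $Z\le3l$. So for small $l$, Sections 5 and 6 apply to every $\theta_w\in(\theta_s,\pi/2]$. It remains to continue the flow beyond $X(\Gamma)$.

### A no-focusing inequality

We claim that if $l$ is small, depending only on $\gamma$ and $M_\infty$, and $\delta$ is then large,
$$h+kw>\tfrac12k'\psi\quad\text{on }\Gamma.\tag{21}$$

Put $d=|\sigma(S')|$. The function $\psi-\delta\sigma$ vanishes on $\xi=0$ and has $t$-derivative $w$. It is nonincreasing in $\zeta$ by (9) and (10), and it is nondecreasing along $\Sigma$. So it is at most $\psi(S')+\delta d$ on $H$. Since $dt\le d\zeta$ along $\Sigma$,
$$\int_L^{L+l}J\,dt\le\iint_Hk'w\,dt\,d\nu\le k(Z/2)\,\big(\psi(S')+\delta d\big).$$
Integrating (20) gives
$$\psi(S')\le1+\Big(\frac1{\Lambda(0)}+o(1)\Big)\Big[\delta l+o(1)\big(\psi(S')+\delta d\big)\Big].$$
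Here $o(1)\to0$ as $l\to0$, uniformly in $\delta$ and $\theta_w$. Since $l=(\Theta'(0)+o(1))d$, inequality (6) shows that for small $l$,
$$\psi\le\psi(S')\le2+\delta d\quad\text{on }\Gamma .$$

Near the sonic line $k'=(1+o(1))/(2|\sigma|)$. On $\Gamma$ we have $|\sigma|\ge d$, so $k'\le1/d$. Therefore $\frac12k'\psi\le1/d+\delta/2$, which is less than $\delta$ for large $\delta$. Since $h+kw\ge\delta$, this proves (21).

### A simple wave

We absorb the remaining waves at the wall, as in classical nozzle design. Parametrize $\Gamma$ by $\xi$. In the following formulas $X_\Gamma,\psi_\Gamma,\varphi_\Gamma,k,q,\rho,e$ are evaluated on $\Gamma$. For $0\le r\le\psi_\Gamma(\xi)$ put
$$\widehat X=X_\Gamma+\frac{\psi_\Gamma-r}q\Big(ke-\frac{e^\perp}\rho\Big),\qquad
\widehat\varphi=\varphi_\Gamma+k(\psi_\Gamma-r),\qquad \widehat\psi=r .$$
Along $\Gamma$ we have $d\theta=-k\,d\sigma$, and hence $k\,d(e/q)=d(e^\perp/(\rho q))$. It follows that $(\widehat X,\widehat\varphi,\widehat\psi)$ satisfies (3). The Jacobian of $\widehat X$ in $(\xi,r)$ is $\widehat\varphi_\xi/(\rho q^2)$. By (10) and (21),
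$$\widehat\varphi_\xi=h+kw-\tfrac12k'(\psi_\Gamma-r)>0 .$$

The streamline $r=0$ continues the wall, and its inclination decreases to $\theta_\infty$. The last straight characteristic runs from this wall to $X(S')$ in the direction $e^\perp/\rho-ke$. This direction points upward, because $k$ is small and $\theta_\infty<\theta_s<\pi/2$.

By Lemma 6, $\widehat X$ is injective and its image lies to the right of $X(\Gamma)$, so it does not overlap $D$. Assigning the velocity $qe$ to the point $\widehat X(\xi,r)$ gives a solution of (1) that is continuous across $X(\Gamma)$.

### The far field

Continue the wall by a ray of inclination $\theta_\infty$. Continue the shock by its tangent ray at $X(S')$. Both the shock ray and the last characteristic have inclination in $(\theta_\infty,\pi)$, so they diverge from the wall ray.

Fill the remaining region with the constant state $S'$. This state is supersonic, is tangent to the wall, and satisfies the jump and entropy conditions on the straight shock.

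The velocity is continuous across both characteristic interfaces, so the result is a weak solution. The inclination of the wall is continuous and nonincreasing from $\theta_w$ to $\theta_\infty$, so the body is convex and its upper boundary is $C^1$. Reflection in the $x$-axis completes the proof. ∎
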